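\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\bnu}{\bm{\nu}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\uMap}{\underline{\mathrm{Map}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\mnorm}[1]{\lVert#1\rVert_{\mathrm m}}
\newcommand{\lnorm}[1]{\lVert#1\rVert_2}
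\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Optimal degenerations with arbitrary singularities]
{On optimal degenerations and $\Theta$-stratifications for Fano varieties with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D23, 14J45, 14E30}
\keywords{Fano varieties, K-stability, moduli, log canonical modifications}

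\begin{document}

\begin{abstract}
We extend the $\Theta$-stratification of the stack of klt log Fano pairs, due to Blum, Halpern-Leistner, Liu and Xu, to a stack of reduced Fano pairs with no bound on their discrepancies. Every such pair that is not K-semistable has a unique optimal destabilizing test configuration. If the pair is not semi-log canonical, this test configuration comes from the semi-log canonical modification of the anticanonical cone. If it is semi-log canonical but not klt, the $L^2$ norm can fail to select a minimizer, and we replace it by an invariant attached to the minimal log canonical center.
\end{abstract}

\maketitle

\section{Introduction}

In geometric invariant theory every unstable point, however degenerate, has a canonical destabilization, and these destabilizations cut the unstable locus into strata. The $\Theta$-stratifications of \cite{HL14} axiomatize this picture for algebraic stacks. For K-stability, Blum, Halpern-Leistner, Liu and Xu \cite{BHLX21} considered the lexicographically ordered invariant
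\[
\bmu=(\mu_1,\mu_2)=\Big(\frac{\Fut}{\mnorm{\cdot}},\frac{\Fut}{\lnorm{\cdot}}\Big)
\]
of special test configurations. Assuming the Optimal Destabilization Conjecture, they proved that $\bmu$ has a unique minimizer on each K-unstable klt log Fano pair, and that the minimizers define a $\Theta$-stratification. Liu, Xu and Zhuang \cite{LXZ22} proved the conjecture, and the properness of K-moduli spaces followed. Properness has since been reproved by birational methods \cite{BLXZ25}, and optimal degenerations have been constructed for other functionals \cite{HanLi24,BLXZ23,Wan24}.

All of these results concern klt pairs. They therefore omit the most unstable Fano varieties, such as a cone over a plane cubic or a union of planes among cubic surfaces. Odaka \cite{Oda13} showed that Fano varieties which are not klt are K-unstable. His destabilizing test configurations are in general not anticanonically polarized, and are not claimed to be optimal. The arguments of \cite{BHLX21} do not reach these varieties, since they rest on the positivity of the stability threshold and on the boundedness that it implies.

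In this paper we remove the klt hypothesis. The function $\mu_1$ turns out to attain its minimum whatever the discrepancies are, and the position of the minimum relative to $-1$ detects the singularities. Below $-1$ the minimizer is unique. At $-1$ it is not, and a new way of breaking ties is needed.

\subsection{Main results}
A \emph{Fano pair} $(X,D)$ consists of a connected, reduced, equidimensional projective scheme that is Gorenstein in codimension one, and an effective $\Q$-divisor with no component in the singular locus, such that $-(K_X+D)$ is ample. When $X$ is $S_2$ there is no further condition. Thus $X$ need not be nodal in codimension one, $D$ may have coefficients greater than one, and every reduced complete intersection with ample anticanonical class is included. We also allow $S_2$ to fail in a controlled way along the non-lc locus; see Definition \ref{d:pair}. A \emph{test configuration} is a $\G_m$-equivariant family of Fano pairs over $\A^1$. By \emph{K-semistable} we mean klt and K-semistable, and by \emph{strictly slc} we mean semi-log canonical but not klt.

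In \S\ref{ss:nu} we define an invariant $\bnu$ of a test configuration from the weights on its central fiber. Its first entry is $\mu_1$, and it is equivalent to $\bmu$ when $\mu_1>-1$.

\begin{thm}\label{t:optimal}
Let $(X,D)$ be a Fano pair that is not K-semistable.
\begin{enumerate}
\item (Existence) Both $\mu_1$ and $\bnu$ attain their minimum on the non-trivial test configurations of $(X,D)$. The minimum $M_1$ of $\mu_1$ is rational, and
\[
\begin{cases}
-1<M_1<0&\text{if $(X,D)$ is klt},\\
M_1=-1&\text{if $(X,D)$ is strictly slc},\\
M_1<-1&\text{if $(X,D)$ is not slc}.
\end{cases}
\]
\item (Uniqueness) The minimizer of $\bnu$ is unique up to scaling. In the klt case it is the special test configuration of \cite{BHLX21}. In the non-slc case it is already the only minimizer of $\mu_1$.
\end{enumerate}
\end{thm}

The new minimizers are explicit. Write $A$ for the log discrepancy and, in the strictly slc case, $W$ for the minimal lc center. Up to a shift and a scaling, the minimizer filters the anticanonical ring by
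\[
s\mapsto\inf\{v(s)\mid A(v)=-1\}
\qquad\text{or}\qquad
s\mapsto\inf\{v(s)\mid A(v)=0,\ v(I_W)=1\},
\]
in the non-slc and the strictly slc case respectively.

Fix $n\geq1$ and $c\in\Q_{>0}$. The $n$-dimensional Fano pairs $(X,c\Delta)$, with $\Delta$ integral, form an algebraic stack $\cM$, which we take with its reduced structure (Proposition \ref{p:stack}).

\begin{thm}\label{t:theta}
The invariant $\bnu$ determines a $\Theta$-stratification of $\cM$ whose semistable locus consists of the K-semistable pairs. Every quasi-compact open substack meets finitely many strata. The klt locus is an open union of strata, on which the stratification is that of \cite{BHLX21}.
\end{thm}

\begin{cor}\label{c:slc}
The stack of slc Fano pairs has a $\Theta$-stratification extending that of \cite{BHLX21}. In any family of Fano pairs, the function $M_1$, extended by zero on K-semistable fibers, is constructible and lower semicontinuous.
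\end{cor}

Both changes to the setting of \cite{BHLX21}, the new tie-break and the weakening of $S_2$, are responses to actual examples.

\begin{prop}\label{p:examples}
\leavevmode
\begin{enumerate}
\item There is an lc toric Fano pair of dimension three on which $\bmu$ has no minimizer.
\item There is a Fano pair $(\PP^3,D)$ such that the unique minimizer of $\mu_1$ has a central fiber which is not $S_2$.
\end{enumerate}
\end{prop}

The klt cases of Theorems \ref{t:optimal} and \ref{t:theta} are deduced from \cite{BHLX21,BLZ22,LXZ22}; the other cases are, to our knowledge, new. We do not treat non-reduced schemes. We also do not claim that the new strata are well-ordered, as the klt ones are.

The main external input is the existence of slc modifications \cite{OX12,FH23}. The idea of destabilizing by such a modification is Odaka's \cite{Oda13}, and lc modifications are also the first step of \cite{LX14}. Degenerations obtained from a choice of lc places appear in \cite{Mor19,ABB23}. Our lifting argument in Proposition \ref{p:lift} is modeled on the proofs of inversion of adjunction in \cite{OX12,Hac14}.

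We set up the stack and the invariant in \S\ref{s:prelim}, and study the two filtrations above in \S\ref{s:filt}. Theorem \ref{t:optimal} is proved in \S\ref{s:min}. The variation of the minimizers is the subject of \S\ref{s:families}, and it leads to Theorem \ref{t:theta} in \S\ref{s:theta}. The examples are in \S\ref{s:examples}.

\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
The ground field $k$ is algebraically closed of characteristic zero. Results about a single pair are also used over algebraically closed extensions of $k$. Our terminology is that of \cite{Kol13}. An open set is \emph{big} if its complement has codimension at least two. A \emph{valuation} on a reduced scheme is a positive rational multiple of $\ord_P$, with $P$ a prime divisor over the normalization. It takes the value $+\infty$ on functions that vanish on the corresponding component.

Let $X$ be reduced, equidimensional, of finite type and Gorenstein in codimension one. Write $\bar X\to\tilde X\to X$ for the normalization and the $S_2$-hull. Let $D$ be an effective \emph{Mumford} $\Q$-divisor, meaning that $X$ is smooth at its generic points. Suppose that $K_X+D$ is $\Q$-Cartier on $\tilde X$. Its pullback is $K_{\bar X}+\bar D$, where $\bar D$ includes the conductor. We write $A$ for the log discrepancy of $(\bar X,\bar D)$, and $\Nlc(X,D)\subset X$ for the image of its non-lc locus.

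\begin{defn}\label{d:pair}
In this situation, $(X,D)$ is a \emph{pair} if $\tilde X\to X$ is bijective and is an isomorphism outside $\Nlc(X,D)$. A \emph{Fano pair} is a connected projective pair of positive dimension, together with an ample $L\in\Pic(X)\otimes\Q$ that agrees with $-(K_X+D)$ on a big open set.
\end{defn}

If $X$ is $S_2$, the condition on $\tilde X$ is vacuous and $L$ is determined. We use the following facts.

\smallskip\noindent
(F1) \emph{At a singular point of codimension one that is not a node, the conductor has coefficient at least $2$ on every branch.} Indeed, let $\cO\subset\bar\cO=\prod\kappa[[t_i]]$ be the complete local ring, with $\kappa$ made algebraically closed, and let $\prod(t_i^{c_i})$ be the conductor. Since $\cO$ is Gorenstein, the socle of $\bar\cO/\cO$ is a line. It is spanned by each $t_i^{c_i-1}$, extended by zero to the other branches. If $c_1=1$, comparing values at the closed points shows that there are two branches and that $c_2=1$, so the point is a node. In particular, a pair is slc in the usual sense exactly on the complement of $\Nlc(X,D)$.

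\smallskip\noindent
(F2) The map $\tilde X\to X$ is bijective if and only if the complete local rings of $X$ at closed points are connected in codimension one \cite[Theorem 3.6]{HH94}. This connectedness passes to Cartier divisors \cite[XIII, 2.1]{SGA2}.

\smallskip\noindent
(F3) Let $X$ be demi-normal and flat over a smooth curve, with a reduced fiber $X_0$. Let $D\geq0$ be a Mumford divisor containing no component of $X_0$, with $K_X+D$ being $\Q$-Cartier. Then $(X,D+X_0)$ is slc at $x\in X_0$ if and only if the normalization of $X_0$, with its different, is lc over $x$. In that case, near $x$, the fiber $X_0$ is demi-normal and $D$ restricts to a Mumford divisor \cite[2.3]{Kol23}.

\smallskip\noindent
(F4) Let $X$ be demi-normal, and let $B\geq0$ be a Mumford $\Q$-divisor with $K_X+B$ being $\Q$-Cartier. There is a projective birational $\pi:Y\to X$, an isomorphism over the nodes of codimension one, such that $(Y,B_Y)$ is slc and $K_Y+B_Y$ is $\pi$-ample. Here $B_Y$ is the reduced exceptional divisor plus the strict transform of $B$ with its coefficients truncated at $1$. This is \cite[Theorem 1.5]{FH23}, which extends \cite{OX12}.

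\smallskip\noindent
(F5) The \emph{strata} of an slc pair are its irreducible components and its lc centers. An intersection of strata is a union of strata. On an slc Fano pair every union $Z$ of strata satisfies $H^1(I_Z)=0$, and so is connected \cite{Fuj14}. Hence a strictly slc Fano pair has a unique lc center $W$ that is contained in every stratum. We give it the reduced structure and write $h_W$ for its Hilbert polynomial with respect to $L$.

\subsection{The moduli stack of Fano pairs}
Over a reduced base $T$, consider triples $(X,\Delta,H)$ of the following kind. The morphism $X\to T$ is flat and proper, and its geometric fibers are connected, reduced, of pure dimension $n$ and Gorenstein in codimension one. The class $H\in\Pic_{X/T}(T)$ is relatively ample. Finally, $\Delta$ is an effective relative Mumford divisor: it is the closure of a relative Cartier divisor on a fiberwise big open set, and it is Mumford on each fiber.

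These triples are the families over reduced bases of a reduced algebraic stack $\cP$, locally of finite type and with affine diagonal. Without $\Delta$ this is standard, since the conditions on the fibers are open. For $X\to S$ with $S_2$ fibers, relative Mumford divisors over reduced $S$-schemes are represented by a separated scheme locally of finite type \cite{Kol19}. To dispense with $S_2$, take $X\subset\PP^N_S$ and a Mumford divisor on a fiber. Locally on $S$, choose a relative complete intersection $X'\supset X$ of relative dimension $n$ that is smooth at the generic points of this divisor. By flatness, $X$ meets the smooth locus of $X'/S$ in an open and closed subscheme. So the divisors that are relative Mumford on both $X$ and $X'$ form an open subfunctor of both functors. These charts glue to a scheme. It is separated because a divisor over a DVR is the closure of its generic fiber.

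Put $D=c\Delta$. Let $U\subset X$ be the fiberwise big open set where $X\to T$ is Gorenstein and $\Delta$ is relatively Cartier. For a positive integer $r$ with $rc\in\Z$, put
\[
N=H\otimes\omega_{U/T}^{\otimes r}(rD).
\]
Let $\cM_r\subset|\cP|$ be the set of geometric points for which $N$ is trivial and $(X,D)$ is a pair. The \emph{degree} of $N$ on a component of a fiber is its degree on a general complete intersection curve in that component.

\begin{lem}\label{l:limit}
Let $(X,\Delta,H)$ be a family in $\cP$ over a smooth pointed curve $(T,0)$, with geometric generic fiber in $\cM_r$. Assume that $N$ has degree zero on each component of $X_0$. After shrinking $T$ around $0$:
\begin{enumerate}
\item $N$ is trivial;
\item $(X,D+X_0)$ is a pair, and the fiber over $0$ lies in $\cM_r$;
\item $\Nlc(X_0,D_0)=X_0\cap\Nlc(X,D+X_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be a parameter at $0$ and $Q=\cO_{\tilde X}/\cO_X$. Since $X_0$ is reduced, $\cO_X/u\to\cO_{\tilde X}/u$ is injective. So $Q$ has no $u$-torsion. We may assume that $\tilde X\to X$ is bijective over $T\setminus0$. If two points lay over $x\in X_0$, then $\cO_{\tilde X}\otimes\cO^h_{X,x}$ would have a non-trivial idempotent. Idempotents depend only on the topology, so it would lie in $\cO^h_{X,x}[1/u]$, and hence in the local ring $\cO^h_{X,x}$. This is impossible. Thus $\tilde X\to X$ is bijective. By (F2), the hull of $X_0$ is bijective and $X_0$ is connected in codimension one.

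A trivialization of $N$ on the generic fiber, multiplied by a power of $u$, gives a regular section $\phi$ of $N$ that is nonzero on some component of $X_0$. On any such component $\phi$ has no zeros in codimension one, because the degree is zero. So $\phi$ is also nonzero on the components that meet it in codimension one, and therefore on all components. This proves (1).

The support of $Q$ is the closure of its generic fiber, so it lies in $\Nlc(X,D+X_0)$. Hence $(X,D+X_0)$ is a pair. Let $x\in X_0\setminus\Nlc(X_0,D_0)$. By (F1), $X_0$ is nodal in codimension one near $x$, and hence so is $X$. Applying (F3) to $\tilde X$ gives $x\notin\Nlc(X,D+X_0)$. Thus $X=\tilde X$ near $x$, and $X_0$ is $S_2$ at $x$. This proves (2) and one inclusion in (3). The other inclusion is adjunction.
\end{proof}

\begin{prop}\label{p:stack}
Each $\cM_r$ is locally closed in $\cP$. With the reduced structures, $H\mapsto H^{\otimes q}$ is an open immersion $\cM_r\to\cM_{rq}$. Hence $\cM=\bigcup_r\cM_r$ is an algebraic stack, locally of finite type with affine diagonal, whose geometric points are the $n$-dimensional Fano pairs $(X,c\Delta)$.
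\end{prop}

\begin{proof}
Over a dense open subset of an integral base, hulls, normalizations, log resolutions and the reflexive extension of $N$ commute with passage to fibers. So $\cM_r$ is constructible. The condition that $N$ have degree zero on every component is constructible. It is stable under generization, because the degree on a component is the sum of the degrees on the components of its limit. So it is open, and $\cM_r$ is closed in this open set by Lemma \ref{l:limit}.

Multiplication by $q$ on Picard spaces is \'etale, so $[q]:\cP\to\cP$ is representable and \'etale. We claim that $\cM_r$ is open in $[q]^{-1}\cM_{rq}$. Consider a family in $[q]^{-1}\cM_{rq}$ over a smooth pointed curve, whose special fiber lies in $\cM_r$. By Lemma \ref{l:limit}, $N^{\otimes q}$ is trivial. It defines a cyclic \'etale cover of $U$ that splits over $U_0$. Extend it to a finite $S_2$ cover $X'\to X$. By (F2), $X'_0$ has $q$ connected components. By Stein factorization the geometric generic fiber has at least as many. So $N$ is trivial on that fiber, which proves the claim.

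Thus $\cM_r\to\cM_{rq}$ is \'etale. Two points in one of its geometric fibers differ by a torsion line bundle that is trivial on $\tilde X$. Such a bundle is trivial, since $\tilde X\to X$ is a universal homeomorphism. So the map is also radicial, and it is an open immersion.
\end{proof}

A \emph{family of Fano pairs} is a morphism to $\cM$ from a reduced scheme. Local stability over a reduced base can be tested on curves \cite[Chapter 4]{Kol23}. So by Lemma \ref{l:limit}, the families with slc fibers are the usual locally stable ones. The klt locus is the reduction of the stack $\bigsqcup_V\cM^{\rm Fano}_{n,V,c}$ of \cite{BHLX21}.

\subsection{Test configurations and their invariants}
Let $\Theta=[\A^1/\G_m]$, and let $t$ be the coordinate on $\A^1$. A \emph{test configuration} $\cX=(\cX,\cD,\cL)$ of $(X,D)$ is a morphism $\Theta\to\cM$ with an identification of the fiber over $1$ with $(X,D)$. It is \emph{special} if its fibers are klt. Using Lemma \ref{l:limit}(1), we always linearize $\cL$ so that it agrees equivariantly with $-(K_{\cX/\A^1}+\cD)$ on $U$.

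Put $R=\bigoplus_{m\in r\N}R_m$, where $R_m=H^0(X,mL)$. We replace $r$ by a multiple whenever it is convenient. For $s\in R_m$, let $o_\cX(s)$ be the largest $j$ such that $t^{-j}s$ extends to a section of $m\cL$. This \emph{order function} determines $\cX$ through its Rees algebra. Its jumping numbers on $R_m$ are the \emph{weights} on $H^0(\cX_0,m\cL_0)$.

Let $E_i$ be the components of $\cX_0$. Then $\ord_{E_i}$ is the Gauss extension, with $t\mapsto1$, of a possibly trivial valuation $v_i$ on $X$. As a rational section of $-m(K_{\cX/\A^1}+\cD)$, the section $s$ has order $v_i(s)-mA(v_i)$ along $E_i$. Both statements hold for any flat equivariant model with reduced central fiber \cite[\S4]{BHJ17}. Since $\cX_0$ is reduced, we obtain
\begin{equation}\label{e:order}
o_\cX(s)=\min_i\big(v_i(s)-mA(v_i)\big).
\end{equation}

The sum of the weights on $R_m$ is a polynomial $w(m)$. The least weight is $m\lmin$, where $\lmin=-\max_iA(v_i)$. Put $e=\lim w(m)/(m\dim R_m)\in\Q$. Following the formulas of \cite[\S2.3]{BHLX21}, also when $\cX_0$ is reducible, we set
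\[
\Fut(\cX)=-e,\qquad\mnorm{\cX}=e-\lmin,
\]
and let $\lnorm{\cX}$ be the limiting standard deviation of the weights divided by $m$. If $\cX$ is non-trivial, then $\G_m$ acts non-trivially on some component of $\cX_0$, and both norms are positive. Note that
\begin{equation}\label{e:mu1}
\mu_1=-1-\frac{\lmin}{e-\lmin}.
\end{equation}

\emph{Scaling} $\cX$ by the base change $t\mapsto t^d$ multiplies $o_\cX$ by $d$. Conversely, an integer-valued positive rational multiple of $o_\cX$ defines a test configuration with the same central fiber. Each non-trivial $\cX$ is a scaling of a unique \emph{primitive} one, that is, one for which $\G_m$ acts faithfully on $\cX_0$.

\subsection{The stability function}\label{ss:nu}
Let $\cX$ be non-trivial with $\lmin\geq0$. Let $h(m)$ be the multiplicity of the weight $0$ on $R_m$, which is a polynomial in $m$. Put
\[
\tau=\begin{cases}
\lmin&\text{if }\lmin>0,\\
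\text{the least positive weight on $R_m$, for $m$ sufficiently divisible}&\text{if }\lmin=0.
\end{cases}
\]
The second quantity is well defined. Once the section ring of $\cX_0$ is generated in degree $m$, it cannot decrease when $m$ is replaced by a multiple. It is also bounded. Indeed, by connectedness some component of $\cX_0$ carries nonzero sections $s$ of weight zero and $s'$ of positive weight, and then $s^js'\neq0$ for all $j$.

Order $\Q[m]$ by the values at $m\gg0$, and order $\R\times\Q[m]\times\R\times\Q[m]$ lexicographically. Define
\[
\bnu(\cX)=\begin{cases}
(\mu_1,\,0,\,\mu_2,\,0)&\text{if }\lmin<0,\\
(\mu_1,\,h,\,e/\tau,\,-w/\tau)&\text{if }\lmin\geq0.
\end{cases}
\]
This is invariant under scaling. Set $M(X,D)=\mathbf 0$ if $(X,D)$ is K-semistable. Otherwise let $M(X,D)$ be the minimum of $\bnu$, which we shall show to exist, and call a minimizer \emph{optimal}. The last entry of $\bnu$ plays no part in selecting the minimizer. It serves to separate strata.

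\begin{lem}\label{l:constant}
The weights, and hence $\bnu$ and primitivity, are locally constant in families of test configurations.
\end{lem}

\begin{proof}
It suffices to treat a family over a smooth curve. Apply Lemma \ref{l:limit}(1) to the family of central fibers. It shows that, locally on the curve, the chosen linearizations come from a linearization of the family. For $m$ sufficiently divisible, the weight spaces of the direct image of $m\cL$ are then locally free and commute with base change.
\end{proof}

\subsection{$\Theta$-stratifications}\label{ss:theta}
Let $\cY$ be an algebraic stack, locally of finite type with affine diagonal. Then $\uMap(\Theta,\cY)$ is algebraic and locally of finite type, and evaluation at $1$ is a representable separated morphism $\ev_1$ to $\cY$ \cite[\S1.1]{HL14}. A \emph{$\Theta$-stratum} is a union of connected components of $\uMap(\Theta,\cY)$ on which $\ev_1$ is a closed immersion. In characteristic zero it suffices that $\ev_1$ be finite and radicial on it \cite[\S2.1]{HL14}.

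A \emph{$\Theta$-stratification} is given by a function $M$ from $|\cY|$ to a totally ordered set, with every $\cY_{\geq\gamma}=\{M\geq\gamma\}$ open, together with a $\Theta$-stratum of each $\cY_{\geq\gamma}$ whose image is $\{M=\gamma\}$.

\section{Filtrations from slc modifications}\label{s:filt}

\subsection{Finite generation}
Let $(C,D_C)$ be an affine pair, $g$ a nonzerodivisor on $C$, and $\epsilon\in\Q_{>0}$. Write $B=D_C+\epsilon\dv g$ and $A_B(v)=A(v)-\epsilon v(g)$. Let $Z\subset C$ be the union of the centers of the valuations with $A_B<0$. For $a>0$ put
\[
\fb_a(C,B)=\{f\in\cO(C)\mid v(f)\geq-aA_B(v)\text{ for all }v\},
\]
and put $\fb_a=\cO(C)$ for $a\leq0$. Thus $f\in\fb_a$ means that $(C,B-\frac1a\dv f)$ is sub-lc on the components of $\bar C$ where $f\neq0$. It is enough to test the prime divisors on a log resolution of $(\bar C,\bar B)$, since a simple normal crossing divisor with coefficients at most one is sub-lc.

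\begin{prop}\label{p:fg}
There are a projective birational morphism $\pi:Y\to C$, an slc pair $(Y,B_Y)$ and an effective $\Q$-Cartier divisor $F$ with the following properties.
\begin{enumerate}
\item $(Y,B_Y+F)$ is crepant to $(C,B)$, and $-F$ is ample.
\item $\pi$ is an isomorphism over $C\setminus Z$, and $\pi^{-1}(Z)=\Supp F\subset\lfloor B_Y\rfloor$.
\item $\fb_a=H^0(Y,\cO_Y(-\lceil aF\rceil))$ for $a\gg0$.
\end{enumerate}
Moreover, $\bigoplus_{j\geq0}\fb_{j/d}$ is finitely generated for every positive integer $d$.
\end{prop}

\begin{proof}
Let $\cO(C')$ consist of the functions on $\bar C$ that lie in $\cO_{C,\eta}$ for all points $\eta\notin Z$ of codimension one. By (F1), $C'$ is demi-normal and the crepant boundary $B'$ is an effective Mumford divisor. The map $C'\to C$ is an isomorphism over $C\setminus Z$.

The non-slc locus of $(C',B')$ is the whole preimage of $Z$. Away from the conductor of $C'\to\tilde C$, this holds because $\tilde C\to C$ is bijective. The conductor has pure codimension one, since both schemes are $S_2$. Each of its components has coefficient greater than one in $B'$, either by (F1) or because $g$ vanishes at the node below it.

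Apply (F4) to $(C',B')$, and define $F$ by (1). By the negativity lemma, $F$ is effective and its support contains all contracted curves. Its components have $A_B<0$ and lie in $\lfloor B_Y\rfloor$. So $Y\to C'$ is finite over the slc locus, and hence an isomorphism there. A fiber over a non-slc point meets $F$. It is connected because $C'$ is $S_2$, so it lies in $F$. This proves (2).

We have $A_B(v)=A_{Y,B_Y}(v)-v(F)\geq-v(F)$, with equality for the components of $F$. Hence $\fb_a(C',B')=H^0(Y,\cO_Y(-\lceil aF\rceil))$ for all $a>0$. As $-F$ is ample, $\bigoplus_j\fb_{j/d}(C',B')$ is finitely generated. Its generators of positive degree vanish over $Z$. So for $a\gg0$ the ideal $\fb_a(C',B')$ lies in the conductor of $C'\to C$, and it equals $\fb_a$. This gives (3). It also shows that $\bigoplus_j\fb_{j/d}(C',B')$ is finite over $\bigoplus_j\fb_{j/d}$, so the latter is finitely generated by the Artin--Tate lemma.
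\end{proof}

We apply this to the cone $C=\Spec R$ over a Fano pair, with $D_C$ the cone over $D$. Its hull is the cone over $\tilde X$, on which $K_C+D_C\sim_\Q0$. If $X\neq\tilde X$, then the vertex lies in $\Nlc(C,D_C)$. So $(C,D_C)$ is a pair.

A log resolution of $\bar C$ is given by the total space of $-rL$ over a log resolution of $\bar X$. The divisor lying over a prime divisor $P$ has the same log discrepancy as $P$, and the zero section has log discrepancy $1/r$. Therefore, if $g\in R_p$ and $\epsilon p<1$, the ideal $\fb_a(C,B)$ is homogeneous and
\begin{equation}\label{e:cone}
\fb_a\cap R_m=\{s\in R_m\mid v(s)\geq-a(A(v)-\epsilon v(g))\text{ for all valuations $v$ on $X$}\}.
\end{equation}

\subsection{Lifting sections}
Let $C\to T$ be the relative cone over a family of Fano pairs on a smooth affine pointed curve $(T,0)$. For $r$ sufficiently divisible, $C_0$ is the cone over $X_0$. By Lemma \ref{l:limit}, $(C,D_C+C_0)$ is a pair after shrinking $T$. Let $B=D_C+\epsilon\dv g$, where $g$ is a nonzerodivisor on both $C$ and $C_0$, and let $B_0$ be its restriction.

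\begin{prop}\label{p:lift}
There is a constant $a_0$ such that, for all $a$, every element of $\fb_a(C_0,B_0)$ lifts to an element of $\fb_{a-a_0}(C,B+C_0)$.
\end{prop}

\begin{proof}
Take $Y$ and $F$ for $(C,B+C_0)$ as in Proposition \ref{p:fg}. Let $S\subset Y$ be the reduced strict transform of $C_0$, with normalization $\bar S$, and write $(K_Y+B_Y)|_{\bar S}=K_{\bar S}+B_{\bar S}$. Then $(\bar S,B_{\bar S}+F|_{\bar S})$ is crepant to $(C_0,B_0)$.

A component $P$ of $F|_{\bar S}$ lies over a point of codimension two in $\bar Y$ at which two boundary components of coefficient one meet. By adjunction on lc surfaces, $P$ has coefficient one in $B_{\bar S}$. So $-A_{B_0}(P)$ is the coefficient of $P$ in $F|_{\bar S}$. Consequently every $f\in\fb_a(C_0,B_0)$ satisfies $\dv f\geq aF|_{\bar S}$ on $\bar S$.

Choose $\ell$ with $\ell F$ Cartier, and let $y$ be a local equation of $\ell F$. Since $\cO_{\bar S}/\cO_S$ is coherent, its $y$-power torsion is killed by a fixed power $y^{j_0}$. Let $j=\lfloor a/\ell\rfloor$. The function $f$ is regular on $S$, and $f/y^j$ is regular on $\bar S$. Hence $f/y^{j-j_0}$ is regular on $S$, that is,
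\[
f\in H^0\big(S,\cO_S(-(j-j_0)\ell F)\big).
\]
For $a$ beyond a fixed bound, Serre vanishing lifts $f$ to $H^0(Y,\cO_Y(-(j-j_0)\ell F))$, which is $\fb_{(j-j_0)\ell}(C,B+C_0)$. For the remaining $a$, enlarge $a_0$ and take any lift.
\end{proof}

\subsection{The canonical filtration}
Let $(X,D)$ be a Fano pair that is not klt. Put
\[
\begin{array}{lll}
\theta=1,&\mathcal V=\{v\mid A(v)=-1\}&\text{if $(X,D)$ is not slc},\\[2pt]
\theta=0,&\mathcal V=\{v\mid A(v)=0,\ v(I_W)=1\}&\text{if $(X,D)$ is strictly slc}.
\end{array}
\]
For $s\in R_m$ define $\chi(s)=\inf_{v\in\mathcal V}v(s)$. We write $\{\chi\geq a\}$ for the corresponding homogeneous ideal of $R$.

To treat the two cases together, we define \emph{admissible} data $(g,\epsilon)$. If $\theta=1$, they are $g=1$ and $\epsilon=1$. If $\theta=0$, they are a nonzerodivisor $g\in H^0(X,I_W(pL))$, for some $p$, and any rational $\epsilon>0$.

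\begin{lem}\label{l:chi}
For admissible $(g,\epsilon)$ and $B=D_C+\epsilon\dv g$, we have
\begin{equation}\label{e:incl}
\fb_{a/\epsilon}(C,B)\subset\{\chi\geq a\}\quad\text{for all }a.
\end{equation}
Equality holds if $\theta=1$. It also holds if $\theta=0$, $p\gg0$, $g$ is general and $\epsilon$ is small. In these cases $\chi=\min_iv_i$ for finitely many $v_i\in\mathcal V$, and $v_i(g)=1-\theta$.
\end{lem}

\begin{proof}
Every $v\in\mathcal V$ has $A(v)-\epsilon v(g)\leq-\epsilon$, which gives \eqref{e:incl}. Take a log resolution of $(\bar X,\bar D)$, and of $I_W$ if $\theta=0$. By Bertini's theorem it also resolves $\dv g$. Consider the prime divisors $P$ on it with $A(P)<\epsilon\ord_P(g)$. If $\theta=1$, they are those with $A(P)<0$. If $\theta=0$ and $\epsilon$ is small, they are those with $A(P)=0$ and $\ord_P(g)=\ord_P(I_W)>0$. In both cases they have multiples $v_i\in\mathcal V$ with $v_i(g)=1-\theta$. By \eqref{e:cone},
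\[
\fb_{a/\epsilon}=\{\min_iv_i\geq a\}\supset\{\chi\geq a\}.\qedhere
\]
\end{proof}

\subsection{Comparison of filtrations}
For the order function $o$ of a multiplicative filtration of $R$, let $e(o)$ be the limit of the mean jumping number on $R_m$ divided by $m$, when it exists. The next lemma is a form of a known strict monotonicity property; compare \cite{BoJ21}.

\begin{lem}\label{l:compare}
Let $o$ be a positive multiple of the order function of a test configuration. Let $o'$ be the order function of a multiplicative filtration for which $e(o')$ exists. Suppose that $o'\geq o-b$ for a constant $b$. Then $e(o')\geq e(o)$, and equality forces $o'\leq o$.
\end{lem}

\begin{proof}
The inequality follows from the inclusions $\{o\geq a\}\subset\{o'\geq a-b\}$. Suppose that $o'(s)>o(s)$ for some $s\in R_p$. By \eqref{e:order}, $o=\min_io_i$, where each $o_i$ is additive on products. Choose $i$ with $o(s)=o_i(s)$. Let $V_m\subset R_m$ be a complement to the sections that vanish on the component carrying $v_i$. Then $\dim V_m$ grows like $m^n$. There is a constant $K$ with $o_i(f)\leq Km$ and $o'(f)\geq-Km$ for all nonzero $f\in V_m$.

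Fix an integer $q$ with $q(o'(s)-o(s))\geq2K+1$, and put $m'=(qp+1)m$. On the nonzero elements of $s^{qm}V_m\subset R_{m'}$ we have
\[
o\leq qm\,o(s)+Km,\qquad o'\geq qm\,o(s)+Km+m.
\]
So for $a$ in an interval of length $m$, the inclusion above has codimension at least $\dim V_m$ in degree $m'$ (we may assume $b\geq0$). Integrating in $a$ and dividing by $m'\dim R_{m'}$ gives $e(o')>e(o)$.
\end{proof}

\section{Existence and uniqueness of minimizers}\label{s:min}

\subsection{The canonical test configuration}

\begin{prop}\label{p:canonical}
Let $(X,D)$ be a Fano pair that is not klt. For $d$ sufficiently divisible, there is a test configuration $\cX$ with
\[
o_\cX(s)=d(\chi(s)+\theta m)\qquad(s\in R_m).
\]
It has $\lmin=\theta d$ and $\tau=d$. If $\theta=0$, then $h=h_W$ and the central fiber is slc.
\end{prop}

\begin{proof}
Take the $v_i$ of Lemma \ref{l:chi}, and choose $d$ so that all $dv_i$ are integer-valued. By that lemma and Proposition \ref{p:fg}, the algebra
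\[
\cR=\bigoplus_{j\in\Z}\{d\chi\geq j\}\,t^{-j}
\]
is finitely generated. Let $\cC=\Spec\cR$, and let $\cX=\Proj\cR$ for the grading by $m$. Let $D_\cC$ and $\cD$ be the closures of the boundaries. After replacing $r$, the complement of the vertices in $\cC$ is a $\G_m$-torsor over $\cX$.

The ring $\cR/t$ embeds in the product of the domains $\gr_{dv_i}R$. So it is reduced, and each of its minimal primes is the kernel of one of the projections. The local ring of $\cC$ at such a prime is a DVR with parameter $t$, and its valuation is the Gauss extension of $dv_i$. We have $A(dv_i)=-\theta d$. Linearize the tautological polarization $\cL$ so that its order function is $d(\chi+\theta m)$. By the discussion preceding \eqref{e:order}, the identification of $\cL$ with $-(K_{\cX/\A^1}+\cD)$ over $t\neq0$ extends across the generic points of $\cX_0$. Likewise, for the birational morphism $\rho:\cC\to C\times\A^1$, we have on $S_2$-hulls
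\begin{equation}\label{e:crepant}
K_\cC+D_\cC+\cC_0=\rho^*(K_{C\times\A^1}+D_C\times\A^1+C\times0)-\theta d\,\cC_0.
\end{equation}

Choose $(g,\epsilon)$ giving equality in \eqref{e:incl}, and put $g'=gt^{-(1-\theta)d}\in\cR$. It vanishes on no component of $\cC_0$. Let $s\in R_m$ satisfy $d\chi(s)\geq j>0$, and put $s'=st^{-j}$. By \eqref{e:crepant},
\begin{equation}\label{e:sublc}
\Big(\cC,\ D_\cC+\cC_0+\epsilon\dv g'-\frac{d\epsilon}{j}\dv s'\Big)
\end{equation}
is crepant to $(C,B-\frac{d\epsilon}{j}\dv s)\times(\A^1,0)$, because the multiples of $\dv t$ cancel. As $s\in\fb_{j/(d\epsilon)}$, it is sub-lc on the components where $s\neq0$.

We now check that $\cX\to\A^1$ is a family in $\cP$. Let $x$ be a point of codimension one in $\cC_0$. We need $\cC_0$ to be Gorenstein at $x$, and smooth at $x$ if $x\in\Supp D_\cC$. Note that $\cC$ satisfies the $S_2$ depth condition at the points of $\cC_0$, since $\cC_0$ is reduced.

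If $\theta=0$, then $\cC$ is demi-normal, and $(\cC,D_\cC+\cC_0)$ is slc by \eqref{e:crepant}. So (F3) applies, and the central fiber is slc.

Let $\theta=1$ and $Z=\Nlc(C,D_C)$. Since $\{d\chi\geq1\}=I_Z$, the elements $s'$ cut out a closed subscheme $\Sigma\simeq Z\times\A^1$ of $\cC$. Outside $\Sigma$ the scheme $\cC$ is demi-normal, and $(\cC,D_\cC+\cC_0)$ is slc by \eqref{e:sublc}. So (F3) applies if $x\notin\Sigma$. Otherwise $x$ maps to a generic point $\eta$ of $Z$ of codimension one in $C$, and there are two cases.
\begin{itemize}
\item If $C$ is smooth at $\eta$, with parameter $y$, then the localization of $\cR$ at $\eta$ is $\cO_{C,\eta}[t,y/t^q]$ for some $q\geq1$. So $\cC_0$ is smooth at $x$.
\item If $C$ is singular at $\eta$, then $\eta\notin\Supp D_C$, and so $x\notin\Supp D_\cC$. Let $\sigma$ generate $\omega_C$ at $\eta$. By \eqref{e:crepant}, the form $t^d\sigma\wedge \mathrm dt$ generates $\omega_\cC$ in codimension one near $x$. The ring $\cO_{\cC,x}$ is Cohen--Macaulay of dimension two, so $\omega_{\cC,x}$ is free. Hence $\cC$ and $\cC_0$ are Gorenstein at $x$.
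\end{itemize}

Thus $\cX$ is a family in $\cP$. Its bundle $N$ has a trivialization in codimension one, and hence on $U$. By Lemma \ref{l:limit}(2), the central fiber is a Fano pair. The stated invariants can be read off from $o_\cX$, using that all the $v_i$ have center $W$ when $\theta=0$.
\end{proof}

\subsection{Minimality}

\begin{prop}\label{p:minimal}
Let $\cX$ be a non-trivial test configuration of a Fano pair $(X,D)$.
\begin{enumerate}
\item If $\mu_1(\cX)<-1$, then $(X,D)$ is not slc and $o_\cX\geq\tau(\chi+m)$.
\item If $(X,D)$ is strictly slc and $\mu_1(\cX)=-1$, then $h\geq h_W$. If moreover $h=h_W$, then $o_\cX\geq\tau\chi$.
\item If $(X,D)$ is klt with stability threshold $\delta$, then $\mu_1(\cX)\geq\delta-1$. If $\delta<1$ and equality holds, then $\cX$ is special.
\end{enumerate}
\end{prop}

\begin{proof}
Let the $v_i$ be as in \eqref{e:order}.

(1) By \eqref{e:mu1}, $\lmin>0$. So $a_i=-A(v_i)\geq\tau>0$ for all $i$. Since $v_i/a_i\in\mathcal V$,
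\[
v_i(s)+ma_i\geq a_i(\chi(s)+m)\geq\tau(\chi(s)+m).
\]

(2) Here $\lmin=0$, so all $A(v_i)$ vanish. The centers of the $v_i$ are therefore strata, and $h$ is the Hilbert polynomial of their reduced union. By (F5), $h\geq h_W$, with equality only if every center is $W$. In that case $\tau=\min_iv_i(I_W)$, and $v_i\geq v_i(I_W)\chi\geq\tau\chi$.

(3) Recall that $\delta=\inf_vA(v)/S(v)>0$, where $S(v)$ is the invariant $e$ of the filtration by $v$ \cite{BlJ20}. Let $v_1$ have the largest log discrepancy, so that $\lmin=-A(v_1)<0$. From $o_\cX\leq v_1-mA(v_1)$ we get $e-\lmin\leq S(v_1)$. Hence
\[
\mu_1\geq A(v_1)/S(v_1)-1\geq\delta-1.
\]
In the case of equality, $v_1$ computes $\delta$, and $o_\cX=v_1-mA(v_1)$ by Lemma \ref{l:compare}. A divisor computing $\delta\leq1$ induces a special test configuration \cite[Theorem 1.1]{BLZ22}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:optimal}]
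Suppose that $(X,D)$ is klt, so that $0<\delta<1$. By \cite[Theorem 1.2]{BHLX21} and \cite{LXZ22}, $\bmu$ has a minimizer among special test configurations. It is unique up to scaling and has $\mu_1=\delta-1$. By Proposition \ref{p:minimal}(3), it is also the unique minimizer of $\bnu$ among all test configurations.

Suppose that $(X,D)$ is not slc. The test configuration of Proposition \ref{p:canonical} has $\mu_1<-1$. In this range $\mu_1=-1-(e/\tau-1)^{-1}$ is a strictly increasing function of $e/\tau$. By Proposition \ref{p:minimal}(1) and Lemma \ref{l:compare}, we have $e/\tau\geq e(\chi)+1$, with equality exactly when $o_\cX=\tau(\chi+m)$.

Suppose that $(X,D)$ is strictly slc. By Propositions \ref{p:canonical} and \ref{p:minimal}, the least value of $(\mu_1,h)$ is $(-1,h_W)$. For the test configurations attaining it, Lemma \ref{l:compare} gives $e/\tau\geq e(\chi)$, with equality exactly when $o_\cX=\tau\chi$.

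In all cases $M_1$ is rational, because $e$ and $\lmin$ are.
\end{proof}

Since $\chi$ is computed on a log resolution, $M$ is unchanged by extensions of algebraically closed fields; for klt pairs see \cite[Proposition 5.5]{BHLX21}. So $M$ is a function on $|\cM|$.

\begin{rem}
For K-unstable klt pairs, $1+M_1$ is the stability threshold. For non-slc pairs, the proof gives the following continuation of it to negative values. Let $f$ be a log resolution of $(\bar X,\bar D)$, and put $G=\sum_P\max\{-A(P),0\}P$ on it. Then
\[
1+M_1=-\frac{L^n}{\int_0^\infty\vol(f^*L-aG)\,da}.
\]
\end{rem}

\section{Minimizers in families}\label{s:families}

\subsection{Constructibility}

\begin{prop}\label{p:generic}
Let $(X,D)\to T$ be a family of Fano pairs over a variety, whose geometric generic fiber is not klt. After a dominant quasi-finite base change, it has a family of test configurations all of whose geometric fibers are primitive and optimal.
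\end{prop}

\begin{proof}
The primitive optimal test configuration of the geometric generic fiber is defined over a finite extension of $k(T)$, and it spreads out. Its order function is $\tau(\chi+\theta m)$. After a further base change, the log resolution in Lemma \ref{l:chi} spreads out to a simultaneous one. So $\theta$ is the same for all fibers. If $\theta=0$, we may assume that $W$ is flat and restricts to the minimal lc center of each fiber. The function $\chi_z$ of the fiber over $z\in T$ is then computed by the fibers of the divisors that compute $\chi$.

Generators of the Rees algebra of the family restrict to generators on each fiber, and their orders along these divisors do not drop under restriction. So the order function over $z$ is at most $\tau(\chi_z+\theta m)$. The reverse inequality follows from Lemma \ref{l:constant} and Proposition \ref{p:minimal}.
\end{proof}

\subsection{Semicontinuity and extension}

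\begin{prop}\label{p:special}
Let $(X,D)\to T$ be a family of Fano pairs over a smooth pointed curve $(T,0)$. Suppose that the fibers over $T\setminus0$ are not klt, and let $\cX^\circ$ be a family of optimal test configurations for them, with $\bnu=\gamma$. Then $M(X_0,D_0)\leq\gamma$. If equality holds, then $\cX^\circ$ extends to a family of test configurations over $T$.
\end{prop}

\begin{proof}
We shrink $T$ around $0$ freely.

\emph{Step 1: the type of the singularities.} If the generic fiber is not slc, neither is $X_0$, by Lemma \ref{l:limit}(3). If the generic fiber is slc and $X_0$ is not, the inequality is strict by Theorem \ref{t:optimal}.

Suppose that both are slc. The minimal lc center of the geometric generic fiber is unique, so it is defined over $k(T)$. Let $W\subset X$ be its closure. Then $W_0$ contains a stratum of $X_0$. Otherwise, for a general section $g$ of $I_W(pL)$ with $p\gg0$ and for $\epsilon$ small, $(X_0,D_0+\epsilon\dv g)$ would be slc. By (F3) the same would hold on the generic fiber, where $g$ vanishes on an lc center. So $X_0$ is strictly slc, and its minimal lc center is a closed subscheme of $W_0$. If it is a proper subscheme, its Hilbert polynomial is smaller, and the inequality is strict.

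We may therefore assume that $\theta$ is the same for both fibers and, if $\theta=0$, that the scheme $W_0$ is the minimal lc center of $X_0$. It remains to compare $(e/\tau,-w/\tau)$.

\emph{Step 2: the limit filtration.} Let $\chi$ and $\chi_0$ belong to the generic and the special fiber. For $s_0\in H^0(X_0,mL_0)$ put
\[
\chi'(s_0)=\max\{\chi(s)\mid s\in H^0(X,mL)\otimes\cO_{T,0}\text{ lifts }s_0\}.
\]
The submodules $\{\chi\geq a\}$ are saturated. So $\chi'$ defines a multiplicative filtration with the same jumping numbers as $\chi$.

Choose $(g_0,\epsilon)$ giving equality in \eqref{e:incl} on $X_0$. By Step 1, $g_0$ lifts to a section $g$ such that $(g,\epsilon)$ is admissible on the generic fiber. Suppose that $\chi_0(s_0)\geq a$. By Proposition \ref{p:lift}, $s_0$ has a lift $s\in\fb_{a/\epsilon-a_0}(C,B+C_0)$, which we may take homogeneous. By \eqref{e:incl} on the geometric generic fiber, $\chi(s)\geq a-\epsilon a_0$. Thus
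\[
\chi'\geq\chi_0-\epsilon a_0.
\]
Lemma \ref{l:compare} gives $e(\chi_0)\leq e(\chi')=e(\chi)$. If this is strict, then $M(X_0,D_0)<\gamma$. If it is an equality, the lemma gives $\chi'\leq\chi_0$. Then $-w/\tau$ on the special fiber is at most its generic value, with equality only if $\chi'=\chi_0$ in sufficiently divisible degrees. This proves that $M(X_0,D_0)\leq\gamma$, and that equality forces $\chi'=\chi_0$.

\emph{Step 3: extension.} Assume $\chi'=\chi_0$, and let $\tau$ be the invariant of $\cX^\circ$. Form the Rees algebra of $\tau(\chi+\theta m)$ on $\bigoplus_mH^0(X,mL)\otimes\cO_{T,0}$. It is flat over $\cO_{T,0}[t]$. Its fiber at $0\in T$ is the Rees algebra of an optimal test configuration $(\cX',\cD')$ of $(X_0,D_0)$. By Nakayama's lemma in each bidegree, it is finitely generated. So it defines a flat polarized family $\cX\to\A^1_T$ that extends $\cX^\circ$ and restricts to $\cX'$.

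It remains to check that the closure $\cD$ of the boundary restricts to $\cD'$. The two could differ only by components of $\cX'_0$. By Lemma \ref{l:limit}(1), the bundle $N$ of $X\to T$ has a trivialization. It pulls back to a rational section $\phi$ of $r(\cL+K_{\cX/\A^1_T}+\cD)$ on the smooth locus of $\cX\to\A^1_T$. Every component of $\{t=0\}$ dominates $T$, and $\phi$ is a unit along it because $\cX^\circ$ carries the chosen linearization. So $\phi$ has no zeros or poles. On the smooth locus of $\cX'\to\A^1$, the same $\phi$ also trivializes $r(\cL+K_{\cX'/\A^1}+\cD')$, since $\tau(\chi_0+\theta m)$ is the order function of $\cX'$. Hence $\cD|_{\cX'}=\cD'$ there. So $\cD$ is a relative Mumford divisor with the required fibers, and $\cX$ is a family of test configurations.
\end{proof}

\subsection{The central fiber of a minimizer}

\begin{prop}\label{p:central}
If $\cX$ is an optimal test configuration of a Fano pair $(X,D)$ that is not klt, then $M(\cX_0,\cD_0)=M(X,D)$.
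\end{prop}

\begin{proof}
After scaling, we may use the notation of Proposition \ref{p:canonical}. Write $(X',D')$ for the central fiber. Its section ring is $\cR/t=\bigoplus_{j\geq0}\gr^j$, where $\gr^j=\{d\chi\geq j\}/\{d\chi>j\}$. The $\G_m$-action defines a product test configuration $\cX'$ of $(X',D')$ with the same weights as $\cX$. We must show that $\cX'$ is optimal. By Propositions \ref{p:canonical} and \ref{p:minimal}, $(X',D')$ is not klt and has the same $\theta$ as $(X,D)$.

Suppose first that $\theta=0$, and let $W'$ be the minimal lc center of $X'$. We claim that its ideal is $\bigoplus_{j>0}\gr^j$. If $s\in R_m$ has $\chi(s)=0$, then $s$ does not vanish on $W$, and so it vanishes on no stratum. Thus $(C,D_C+\epsilon'\dv s)$ is slc for small $\epsilon'>0$. By \eqref{e:crepant} and adjunction, so is $(\cC_0,D_{\cC_0}+\epsilon'\dv\bar s)$, where $\bar s\in\gr^0$ is the class of $s$. Hence $\bar s$ does not vanish on $W'$. The ideal of $W'$ is $\G_m$-invariant, so it is contained in $\bigoplus_{j>0}\gr^j$. Proposition \ref{p:minimal}(2) gives $h\geq h_{W'}$, and the claim follows. In particular $h=h_{W'}$.

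In both cases, the restriction $\bar g$ of $g'$ to $\cC_0$ now gives admissible data $(\bar g,\epsilon)$ on $X'$. Let $\bar s\in\gr^j$ be the class of $s\in R_m$, with $j>0$. Apply adjunction to \eqref{e:sublc} along each component of $\cC_0$ on which $\bar s\neq0$. This gives
\[
\bar s\in\fb_{j/(d\epsilon)}(\cC_0,D_{\cC_0}+\epsilon\dv\bar g).
\]
By \eqref{e:incl}, $\chi_{X'}(\bar s)\geq j/d$. Hence $o_{\cX'}\leq d(\chi_{X'}+\theta m)$. Proposition \ref{p:minimal} gives the reverse inequality, so $\cX'$ is optimal.
\end{proof}

\section{Construction of the $\Theta$-stratification}\label{s:theta}

On the klt locus we use the following result, which is \cite[Theorem 7.3]{BHLX21} made unconditional by \cite{LXZ22}. The minimum of $\bmu$ is constructible and lower semicontinuous, and the primitive minimizers form the strata of a $\Theta$-stratification.

\begin{prop}\label{p:open}
The function $M$ takes finitely many values on each scheme of finite type over $k$ mapping to $\cM$, and every $\cM_{\geq\gamma}=\{M\geq\gamma\}$ is open.
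\end{prop}

\begin{proof}
On a variety mapping to $\cM$, the function $M$ is constant on a dense open set. If the geometric generic fiber is klt, this is the result just quoted. Otherwise it follows from Proposition \ref{p:generic} and Lemma \ref{l:constant}. By Noetherian induction, $M$ is constructible.

Semicontinuity can therefore be tested on smooth pointed curves. If the generic fiber is not klt, use Propositions \ref{p:generic} and \ref{p:special}. If it is klt and the special fiber is not, use Theorem \ref{t:optimal}. If both are klt, use the quoted result.
\end{proof}

For a value $\gamma\neq\mathbf 0$ of $M$, let $\cS_\gamma\subset\uMap(\Theta,\cM_{\geq\gamma})$ be the locus of primitive test configurations with $\bnu=\gamma$. It is a union of connected components by Lemma \ref{l:constant}. Let $\cS_{\mathbf 0}$ consist of the trivial test configurations of K-semistable pairs.

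\begin{proof}[Proof of Theorem \ref{t:theta}]
If the first entry of $\gamma$ is greater than $-1$, then $\cM_{\geq\gamma}$ lies in the klt locus, and $\cS_\gamma$ is the stratum of \cite{BHLX21} restricted to the reduced stack.

Suppose that the first entry is at most $-1$. Let $T\to\cM_{\geq\gamma}$ be a smooth morphism from an affine scheme of finite type, and put $S=\cS_\gamma\times_{\cM_{\geq\gamma}}T$. This is a separated algebraic space, locally of finite type over $T$. By \S\ref{ss:theta}, it suffices to prove that $S\to T$ is finite and radicial with image $\{M=\gamma\}$.

A geometric point of $T$ with $M>\gamma$ has no lift to $S$. One with $M=\gamma$ has exactly one primitive optimal test configuration by Theorem \ref{t:optimal}, and that test configuration maps to $\cM_{\geq\gamma}$ by Proposition \ref{p:central}. So $S\to T$ is radicial with the stated image. By Proposition \ref{p:generic} and Noetherian induction, this image is covered by finitely many varieties that map to $S$. They cover $S$, so $S$ is of finite type.

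By Zariski's main theorem, $S$ is a dense open subscheme of a finite $T$-scheme $S'$. If $S\neq S'$, choose a map from a smooth pointed curve to $S'$ that sends only the marked point outside $S$. At that point $M\geq\gamma$. By Proposition \ref{p:special}, equality holds and the family of test configurations extends. The extension lies in $\cS_\gamma$ by Lemma \ref{l:constant} and Proposition \ref{p:central}. This contradicts the separatedness of $S'$. Hence $S\to T$ is finite.

The remaining assertions follow from Proposition \ref{p:open} and Theorem \ref{t:optimal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:slc}]
The slc locus is $\{M_1\geq-1\}$, which is a union of substacks $\cM_{\geq\gamma}$. The assertion about $M_1$ follows from Proposition \ref{p:open}.
\end{proof}

\section{Two examples}\label{s:examples}

\subsection{The $L^2$ norm on a strictly lc pair}

\begin{proof}[Proof of Proposition \ref{p:examples}(1)]
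Let $X$ be the toric threefold of the polytope
\[
\Pi=\{(x,y,z)\in\R^3\mid|x|\leq y\leq z,\ z+|x|\leq1\}.
\]
Let $D$ be the sum of the three divisors whose facets contain the origin. The other two facets are at lattice distance one from the origin. So $\Pi$ is the polytope of $-(K_X+D)$, and $(X,D)$ is a strictly lc Fano pair. Its lc places are lc places of the full toric boundary. They are therefore toric, and they correspond to the rational linear forms that are non-negative on $\Pi$.

By \eqref{e:order}, a test configuration with $\mu_1=-1$ is given by a nonzero minimum $f$ of finitely many such forms. Conversely, a multiple of any such $f$ defines an anticanonically polarized toric degeneration with reduced slc central fiber. The weights are distributed as the values of $f$ on $\Pi$. So minimizing $\mu_2$ among these test configurations amounts to maximizing $\int_\Pi f/\lVert f\rVert_{L^2(\Pi)}$.

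For $0\leq b\leq1$ and $q=1+b$, put
\[
\Phi(b)=\frac54\cdot\frac{\int_0^b(1+a)^{-4}\,da}{\int_0^b(1+a)^{-5}\,da}
=\frac53\Big(1-\frac1{(q+1)(q^2+1)}\Big),
\qquad f_*=z\,\Phi(y/z).
\]
On $[1,2]$ the functions $1/(q+1)$ and $1/(q^2+1)$ are positive, decreasing and strictly convex. So $\Phi$ is positive and strictly concave. Hence $f_*$ is a uniform limit of functions $f$ as above, but it is not piecewise linear.

Let $f$ be concave and homogeneous of degree one. Write $(x,y,z)=z(a,b,1)$ and integrate in $z$. This gives
\[
\int_\Pi f\,(1-f_*)=\int_0^1\!\int_0^b\big(f(a,b,1)+f(-a,b,1)\big)\,
\frac{1+a-\frac45\Phi(b)}{4(1+a)^5}\,da\,db.
\]
For fixed $b$, the last factor has integral zero and changes sign once, from negative to positive. The first factor is non-increasing in $a$, by concavity. So $\int f\leq\int ff_*$, with equality for $f=f_*$. By the Cauchy--Schwarz inequality, $\int f/\lVert f\rVert\leq\lVert f_*\rVert$, with equality exactly for positive multiples of $f_*$. The supremum over test configurations is therefore $\lVert f_*\rVert$, and it is not attained.
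\end{proof}

In this example the minimizer of $\bnu$ is the product test configuration $f=z$. Indeed, the cone over $\Pi$ is spanned by $(0,0,1)$ and $(\pm1,1,1)$, and every $v\in\mathcal V$ is at least $1$ at these points.

\subsection{A minimizer whose central fiber is not $S_2$}

\begin{proof}[Proof of Proposition \ref{p:examples}(2)]
Let $S=(y^2z=x^3)\subset\PP^3$ be the cone over a cuspidal cubic, and let $D=\frac54S$. Then $(\PP^3,D)$ is a Fano pair with non-lc locus $S$. By the proof of Proposition \ref{p:canonical}, the optimal central fiber $\cX_0$ is slc away from a copy of $S$, and is smooth at the generic point of that copy. If $\cX_0$ were $S_2$, it would be demi-normal, and hence seminormal. A power of $z$ has weight zero. It defines a $\G_m$-invariant affine open subset of $\cX_0$ whose ring of invariants is the coordinate ring of $S\cap(z\neq0)$. The degree zero part of a seminormal graded ring is seminormal, whereas this surface is not.
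\end{proof}

\end{document}
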